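\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate[0]{label=(\roman*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{A dimension-free structure theorem for subset sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a structure theorem for the subset sums of an arbitrary finite set of integers, with no density hypothesis and with absolute constants. If $A$ has $e^k$ subset sums, then all but $O(k)$ of its elements can be lifted to $\Z^d$, for some $d\le k$, so that every lattice point in the middle fifth of the zonotope they generate is a subset sum. This extends the structure theory of Szemer\'edi and Vu and of Conlon, Fox and Pham from subsets of $[N]$ of polynomial size to subsets of size $C\log N$, which is best possible. As an application, we show that the subset sums of a sequence $A$ cover a finite abelian group $G$ whenever $\sum_{a\in A}\|\chi(a)\|\ge C\log|G|$ for all non-trivial characters $\chi$, which is also best possible, and we give corresponding criteria for long intervals of subset sums and for Ramsey completeness. The proof rests on a covering theorem for lattices, obtained by studying the singularities of Laurent polynomials.
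\end{abstract}

\section{Introduction}

Since the work of Hardy and Littlewood, a guiding principle in additive number theory has been that an integer should be representable as a sum of a prescribed kind unless this is ruled out for reasons of size or congruence. The principle has been confirmed for many particular sequences, such as the primes and the $k^{\textrm{th}}$ powers. In this paper, we show that, for sums of distinct terms, a form of it holds for every finite set of integers.

For a finite set or sequence $A$ in an abelian group, write $\Sigma(A)$ for the set of sums of its subsets. Freiman~\cite{Fr} and S\'ark\"ozy~\cite{Sar} proved that if $A\subseteq[N]$ has at least $C\sqrt{N\log N}$ elements, then $\Sigma(A)$ contains an arithmetic progression of length $N$. Szemer\'edi and Vu~\cite{SV} removed the logarithm, thereby settling conjectures of Erd\H{o}s and Folkman, and in~\cite{SV2} they found large generalized arithmetic progressions in $\Sigma(A)$ when $|A|\ge N^{c}$ for any fixed $c>0$. Conlon, Fox and Pham~\cite{CFP} developed a method for finding long intervals in $\Sigma(A)$ and used it to solve problems of Burr and Erd\H{o}s, Alon and Erd\H{o}s, and Erd\H{o}s and Graham. They later proved a general structure theorem~\cite{CFP2}: if $|A|\ge N^c$, then most of $A$ lies in a progression of dimension $O_c(1)$, a large dilate of which has a translate inside $\Sigma(A)$. This theorem underlies the determination by Pham and Zakharov~\cite{PZ} of the exponent in the Erd\H{o}s--Straus problem on non-averaging sets. For related results in bounded dimension, see~\cite{CDK,CHMZ,NV}.

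The constants in these structure theorems depend on the dimension, which is why they concern sets of polynomial size. The natural threshold, however, is logarithmic. Distinct subsets are forced to have equal sums as soon as $|A|$ is a little larger than $\log_2N$, and the sparsest Ramsey complete sequences are built from sets of size $O(\log N)$. In~\cite{CFP}, such sets are handled by choosing them at random. Our main result describes the subset sums of all sets, down to this threshold. Its proof has three steps:
\begin{enumerate}
\item We give a criterion for the translates of a convex body by a lattice to cover space, with constants that do not depend on the dimension.
\item Inside the lattice of linear relations between the elements of $A$, we find a sublattice of small corank to which the criterion applies, the body being a cube of side less than $3$.
\item We use this sublattice to round fractional representations to subset sums.
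\end{enumerate}
Most of the work is in step (i), which uses tools from complex algebraic geometry. We now describe the results in detail.

\subsection{The structure of subset sums}

The conditions of size that govern $\Sigma(A)$ may only be visible in higher dimensions. For instance, if the elements of $A$ have the form $x+Ly$ with $x$ and $y$ much smaller than $L$, then $A$ behaves like a subset of $\Z^2$. In general, suppose that $\phi:\Z^d\to\Z$ is a homomorphism and that $\phi(b_a)=a$ for each $a\in A$. Then every subset sum of $A$ is the image of a lattice point in the zonotope $\sum_a[0,1]b_a$. Our first theorem says that, once a few elements have been set aside, there is a lift for which the converse holds throughout the middle fifth of the zonotope.

\begin{thm}\label{thm:main}
There is a constant $C$ such that the following holds. Let $A$ be a finite set of integers and let $k=\log|\Sigma(A)|$. Then there are a set $A'\subseteq A$ with $|A\setminus A'|\le Ck$, an integer $d\le k$, a homomorphism $\phi:\Z^d\to\Z$ and vectors $b_a\in\Z^d$ with $\phi(b_a)=a$ for $a\in A'$ such that
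\begin{enumerate}
\item every point of $\Z^d$ in $\sum_{a\in A'}[2/5,3/5]\,b_a$ is a subset sum of the $b_a$ and
\item the sets $Q_s=\phi\big(\Z^d\cap\sum_{a\in A'}[-s,s]\,b_a\big)$ satisfy $A'\subseteq Q_{1/11}$ and, for some integer $t$,
\[
t+Q_{1/11}\subseteq\Sigma(A')\subseteq Q_1.
\]
\end{enumerate}
\end{thm}

Thus, $\Sigma(A')$ lies between two convex progressions whose defining bodies differ by a dilation of $11$, however large the dimension may be. If $A\subseteq[N]$ with $N\ge2$, then $k\le2\log N$, so only $O(\log N)$ elements are discarded. This is best possible up to the constant. Indeed, the subset sums of the powers of three contain no three-term arithmetic progression, so for them (ii) forces $A'$ to be empty.

We will prove a more general statement, which includes finite groups and allows the dimension to be lowered by discarding more elements. If $H=\Z^d\oplus F$ with $F$ finite, we write $\bar h\in\Z^d$ for the first component of $h\in H$.

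\begin{thm}\label{thm:general}
There is a constant $C$ such that the following holds. Let $A=(a_i)$ be a finite sequence in an abelian group $G$. Suppose either that $G$ is torsion-free and $k=\log|\Sigma(A)|>0$ or that $G$ is finite and $k=\log|G|>0$. Let $M\ge C$ and $d_0=Ck/\log M$. Then there are a subsequence $A'=(a_i)_{i\in I}$ omitting at most $CMk$ terms, a group $H=\Z^d\oplus F$ with $d\le d_0$ and $F$ finite, generators $(b_i)_{i\in I}$ of $H$ and a homomorphism $\phi:H\to G$ with $\phi(b_i)=a_i$ such that, writing
\[
Z=\sum_{i\in I}[-1,1]\,\bar b_i\qquad\text{and}\qquad Q_s=\phi(\{h\in H:\bar h\in sZ\}),
\]
\begin{enumerate}
\item every $h\in H$ with $\bar h\in\sum_{i\in I}[2/5,3/5]\,\bar b_i$ is a subset sum of the $b_i$,
\item $t+Q_{1/11}\subseteq\Sigma(A')\subseteq Q_1$ for some $t\in G$,
\item $M\bar b_i\in Z$ for all $i\in I$ and
\item $\phi$ is injective on $\{h\in H:\bar h\in Z/(200d_0)\}$.
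\end{enumerate}
If $G$ is torsion-free, then $F$ is trivial.
\end{thm}

Theorem~\ref{thm:main} follows by taking $M$ to be a large constant. At the other extreme, if $A\subseteq[N]$ has size at least $N^c$, then we may take $M=|A|^{1/2}$ and obtain a proper progression of dimension $O(1/c)$, as in~\cite{CFP2,SV2}. We do not recover the sharp threshold $C\sqrt N$ of~\cite{CFP,SV}, since the factor $k$ in the number of omitted terms costs a logarithm in that range.

A common strategy in this area is to reduce questions about subset sums to questions about iterated sumsets, where terms may be repeated. Parts (ii) and (iii) of Theorem~\ref{thm:general}, applied with $M=\max(C,11\ell)$, carry out such a reduction for every set.

\begin{cor}
There is a constant $C$ such that, for every finite set of integers $A$ and every positive integer $\ell$, there is $A'\subseteq A$ with $|A\setminus A'|\le C\ell\log|\Sigma(A)|$ such that $\Sigma(A')$ contains a translate of the $\ell$-fold sumset of $A'\cup(-A')\cup\{0\}$.
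\end{cor}

\subsection{Criteria for completeness}

There is also a dual description of $\Sigma(A)$, which does not refer to a lift. By a character of $G$, we mean a homomorphism $\chi:G\to\R/\Z$, and we write $\|x\|$ for the distance from $x$ to the nearest integer. Let
\[
B_\epsilon(A)=\Big\{g\in G:\|\chi(g)\|\le\epsilon\sum_{a\in A}\|\chi(a)\|\text{ for all characters }\chi\Big\}.
\]
The triangle inequality gives $\Sigma(A)\subseteq B_1(A)$. The next result is a converse.

\begin{thm}\label{thm:dual}
There is a constant $C$ such that, for $A$, $G$ and $k$ as in Theorem~\ref{thm:general}, there are a subsequence $A'$ omitting at most $Ck$ terms of $A$ and an element $t\in G$ with
\[
t+B_{1/(55k)}(A')\subseteq\Sigma(A')\subseteq B_1(A').
\]
\end{thm}

Recall that an infinite sequence of positive integers is \emph{complete} if its subset sums include all large integers. Cassels~\cite{Cas} proved that, under a growth condition, $A$ is complete if $\sum_{a\in A}\|\theta a\|^2$ diverges for all $\theta\in(0,1)$. Erd\H{o}s~\cite{Er} conjectured a stronger statement, in which the square is replaced by the first power (see~\cite{Fan} for recent work on this conjecture). Theorem~\ref{thm:dual} gives a first-power criterion for finite sets.

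\begin{cor}\label{cor:criterion}
There is a constant $C$ such that the following hold.
\begin{enumerate}
\item If $A$ is a finite sequence in a finite abelian group $G$ and $\sum_{a\in A}\|\chi(a)\|\ge C\log|G|$ for every non-trivial character $\chi$, then $\Sigma(A)=G$.
\item If $N\ge2$, $A\subseteq[N]$ and $\sum_{a\in A}\|\theta a\|\ge C\log N$ for every $\theta\in[\frac1{2N},\frac12]$, then $\Sigma(A)$ contains $2N$ consecutive integers.
\end{enumerate}
\end{cor}

The logarithm in (i) is needed. For a large prime $p$, a union bound shows that $n=\lfloor\log_2p\rfloor$ random elements of $\Z_p$ are likely to satisfy $\sum_a\|\chi(a)\|\ge n/100$ for all non-trivial $\chi$, yet they have fewer than $p$ subset sums. The usual Fourier argument proves (i) with $\|\chi(a)\|^2$ in place of $\|\chi(a)\|$, which is much weaker. That version applies to $\{1,\dots,n\}\subseteq\Z_p$ only when $n$ exceeds $p^{2/3}$, whereas (i) applies to every subset of $\Z_p$ of size at least $C'\sqrt{p\log p}$.

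A set of positive integers is \emph{$r$-Ramsey complete} if, however it is colored with $r$ colors, every large integer is a monochromatic subset sum. Conlon, Fox and Pham~\cite{CFP} established this property for suitable random sequences and for complete polynomial sequences. We obtain a sufficient condition that makes sense for any set.

\begin{cor}\label{cor:ramsey}
Let $A$ be a set of positive integers and let $A_x=A\cap(x,2x]$. Suppose that, for all large integers $x$, every subset of $A_x$ of size at least $|A_x|/(10r)$ satisfies the hypothesis of Corollary~\ref{cor:criterion}(ii) with $N=2x$. Then $A$ is $r$-Ramsey complete.
\end{cor}

\subsection{A covering theorem for lattices}

For a continuously differentiable probability density $f$ on $\R^n$ with compact support, define the norm
\[
\|w\|_f=\frac12\int|\partial_wf|.
\]
This is the rate at which $f$ moves in total variation when it is translated in the direction $w$. Our main tool says that the support of $f$ is large enough for a lattice covering provided that, in this norm, every quotient of the lattice is fine enough.

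\begin{thm}\label{thm:cover}
Let $K\subset\R^n$ be an origin-symmetric convex body and let $f$ be an even, continuously differentiable probability density supported in $K$. Let $\Lambda\subseteq\Z^n$ be a lattice with real span $W$. Suppose that, for every primitive sublattice $\Gamma$ of corank $m\ge1$ in $\Lambda$, there are $w_1,\dots,w_m\in W$ with
\[
\|w_j\|_f<1/e\ \text{ for all }j\qquad\text{and}\qquad\vol(\Gamma,w_1,\dots,w_m)\ge\det\Lambda.
\]
Then $W\subseteq K+\Lambda$.
\end{thm}

The value of the constant matters here. It allows us to take $K$ to be a cube of side slightly more than $e$, and we obtain coefficients in $\{0,1\}$ because $e<3$.

\subsection*{Organization of the paper}

Section~\ref{sec:overview} collects the tools we need and outlines the argument. We prove Theorem~\ref{thm:cover} in Section~\ref{sec:cover} and deduce Theorem~\ref{thm:general} in Section~\ref{sec:structure}. Theorem~\ref{thm:dual} and its corollaries are proved in Section~\ref{sec:dual}.

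\subsection*{Notation}

Logarithms are natural, $\Ent$ denotes Shannon entropy, $\dtv$ is total variation distance and $|w|$ is Euclidean length. We write $\vol(w_1,\dots,w_m)$ for the $m$-dimensional volume of the parallelepiped spanned by the $w_j$, with the value $1$ for the empty list. A lattice appearing in such a list stands for any of its bases, so that $\det\Gamma=\vol(\Gamma)$. A sublattice $\Gamma$ of $\Lambda$ is \emph{primitive} if $\Lambda/\Gamma$ is torsion-free.

\section{Overview of the proofs}\label{sec:overview}

\subsection{Some useful tools}

Let $T=(\C^*)^r$, with identity $1$. A \emph{divisor} is a combination $D=\sum_jc_j\dv f_j$ of the zero loci, counted with multiplicity, of non-zero Laurent polynomials, where the $c_j$ are rational. It is \emph{effective} if it can be written with all $c_j\ge0$. By a \emph{valuation}, we always mean the order of vanishing $v=\ord_F$ along a prime divisor $F$ on a smooth variety $Y$ equipped with a proper birational morphism $\rho:Y\to T$. Its \emph{center} is $\rho(F)$ and its \emph{log discrepancy} $\ld(v)$ is one more than the order of the Jacobian of $\rho$ along $F$. We put $v(D)=\sum_jc_jv(f_j)$.

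An effective divisor $D$ is \emph{log canonical} if $v(D)\le\ld(v)$ for all $v$. In this case, a valuation giving equality is a \emph{place} of $D$ and its center is a \emph{center} of $D$. We will use the following standard facts, for which see \cite[Section 2.3]{KM}, \cite[Chapter 9]{Laz} and~\cite{DK}.

\begin{itemize}
\item[(F1)] Whether $D$ is log canonical can be checked on the divisors of any one log resolution, and a log resolution can be chosen to contain any finitely many given valuations. A log canonical divisor has finitely many centers, namely, the images of the components of intersections of its places on a log resolution. Moreover, $\prod_j|f_j|^{-2(1-\epsilon)c_j}$ is then locally integrable for $0<\epsilon<1$.
\item[(F2)] If two places $F_0$ and $F_1$ on a log resolution meet, then, for every component of $F_0\cap F_1$ and every positive integer $N$, the monomial valuation along this component with weights $N$ and $1$ is also a place.
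\item[(F3)] Suppose that the $f_j$ vary in an algebraic family. By generic smoothness and Noetherian induction, the members of the family have log resolutions on which, in total, only finitely many vectors $(\ld(v),v(f_1),v(f_2),\dots)$ occur. Moreover, the log canonical threshold at $1$, that is, the infimum of $\ld(v)/v(D)$ over all $v$ whose center contains $1$, is lower semicontinuous in the family.
\end{itemize}

If $D$ is log canonical and $X$ is a proper closed subset of $T$ in the Zariski topology, then, by (F1), there is a non-zero Laurent polynomial which vanishes on $X$ but on no center of $D$ that is not contained in $X$. We call such a polynomial a \emph{test function} for $X$. The following lemma is a form of the Koll\'ar--Shokurov connectedness theorem.

\begin{lem}\label{lem:connected}
Let $D$ be log canonical and let $B$ be a divisor such that $D+\eta B$ is effective for small $\eta>0$. Let $\rho:Y\to T$ be a log resolution of the union of their supports. Then the union of those places $F\subset Y$ of $D$ with $\ord_F(B)>0$ meets each fiber of $\rho$ in a connected set.
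\end{lem}

\begin{proof}
For rational $0<\epsilon\ll\eta\ll1$, these are exactly the divisors $F\subset Y$ on which the effective divisor $(1-\epsilon)(D+\eta B)$ has order at least $\ld(\ord_F)$. The result is therefore a case of \cite[Theorem 5.48]{KM}.
\end{proof}

The next lemma is our link between singularities and coverings. It uses H\"ormander's theorem in the following form~\cite[Chapter VIII, Section 6]{Dem}. If $\varphi$ is plurisubharmonic on a pseudoconvex domain in $\C^r$, $\eta>0$ and $g$ is a compactly supported $\bar\partial$-closed $(0,1)$-form with $\int|g|^2e^{-\varphi}<\infty$, then there is a solution to $\bar\partial h=g$ with $\int|h|^2e^{-\varphi}(1+|z|^2)^{-\eta}<\infty$.

\begin{lem}\label{lem:hormander}
Suppose that $D=\sum_jc_j\dv f_j$, with all $c_j\ge0$, is log canonical and has $\{1\}$ as a center. Let $P=\sum_jc_jP_j$, where $P_j$ is the Newton polytope of $f_j$. Then $P+\Z^r=\R^r$.
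\end{lem}

\begin{proof}
Fix $u\in\R^r$ and a place $v$ with center $\{1\}$. For $0<\eta<1$, let $\epsilon=\eta/\ld(v)$ and consider the plurisubharmonic function on $T$ given by
\[
\varphi=2(1-\epsilon)\sum_jc_j\log|f_j|+2\eta\log|z-1|+2\sum_i(1-u_i)\log|z_i|.
\]
By (F1), $e^{-\varphi}$ is locally integrable away from $1$. It is not integrable in any neighborhood of $1$, since $(1-\epsilon)v(D)+\eta\ge\ld(v)$. Let $\psi$ be a smooth function with compact support in $T$ which equals $1$ near $1$ and solve $\bar\partial h=\bar\partial\psi$ as above. Then $h$ is holomorphic near $1$ and the integrability condition forces $h(1)=0$. Hence, $\psi-h$ is a non-zero holomorphic function on $T$.

Write $z_i=e^{s_i+\mathrm{i}\vartheta_i}$ and let $p(s)$ be the support function of $P'=(1-\epsilon)P+[-2\eta,2\eta]^r$. The measure $e^{-\varphi}(1+|z|^2)^{-\eta}\,dV$ dominates a positive multiple of $e^{2\langle u,s\rangle-2p(s)}\,ds\,d\vartheta$. Both $h$ and $\psi$ are therefore square-integrable for the latter measure. By Parseval's identity, so is some monomial $z^x$ in the Laurent series of $\psi-h$. That is, $\int e^{2\langle x+u,s\rangle-2p(s)}\,ds<\infty$, which is possible only if $x+u\in P'$. Since $P+\Z^r$ is closed, letting $\eta\to0$ gives $u\in P+\Z^r$.
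\end{proof}

We will also need two elementary observations. First, any two filtrations of a finite-dimensional vector space have a common \emph{adapted} basis, meaning a basis such that every subspace in either filtration is spanned by some of its members. Second, if $P$ is compact and $P+\Gamma$ contains a translate of the span of the lattice $\Gamma$, then $\Gamma$ is generated by $\Gamma\cap(P-P)$. This holds because the translates of $P$ form a locally finite closed cover of a connected set.

\subsection{Outline of the argument}

Let $\Lambda\subseteq\Z^n$ be a lattice of relations between $a_1,\dots,a_n$ and suppose that every point in its span $W$ is at $\ell_\infty$-distance less than $7/5$ from $\Lambda$. If an integer vector is congruent modulo $W$ to a point of $[2/5,3/5]^n$, then it is congruent modulo $\Lambda$ to an integer vector in $(-1,2)^n$, that is, to a point of $\{0,1\}^n$. Theorem~\ref{thm:general} therefore amounts to finding a large lattice of relations with small covering radius.

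By Lemma~\ref{lem:hormander}, we should look for polynomials with small Newton polytopes which are very singular at $1$, but not too singular elsewhere. The first requirement can be met by counting dimensions. There are about $(e\tau)^m$ monomials of degree at most $\tau m$ in $m$ variables when $\tau$ and $m$ are large, and this is the source of the constant $e$. For the second requirement, we add polynomials gradually and stop whenever the divisor is about to cease being log canonical. If we always add whole bases of spaces spanned by monomials, then the smallest center is a subtorus. We continue with spaces that restrict injectively to this subtorus, forcing it to shrink. There may be as many as $n$ stages, so we cannot afford to pay for them separately. The key point, Lemma~\ref{lem:entropy}, is a single entropy inequality which bounds the cost of all the stages together.

Several ingredients come from elsewhere. Cutting down centers is a familiar technique from work on Fujita's conjecture~\cite{AS,Kaw}. Divisors formed by averaging over a basis were introduced by Fujita and Odaka~\cite{FO}, and our use of bases adapted to two valuations and of a smallest center follows Abban and Zhuang~\cite{AZ} and Zhuang~\cite{Zh}. Complex-analytic methods have been applied to lattice points in work on Ehrhart's conjecture~\cite{BB,OAI}, while directional total variation appears in the work of Guo, Fang and Lu~\cite{GFL} on vector balancing.

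\section{The covering theorem}\label{sec:cover}

\subsection{Systems of blocks}

Throughout this section, $\Lambda\subseteq\Z^n$ is a non-zero lattice and $T=\Hom(\Lambda,\C^*)$. The monomials $z^x$ with $x\in\Lambda$ form a basis for the Laurent polynomials on $T$. The subtori of $T$ correspond to the primitive sublattices $\Gamma$ of $\Lambda$, the subtorus being given by the equations $z^\gamma=1$ for $\gamma\in\Gamma$.

A \emph{block} is a non-empty finite subset $E$ of a coset of $\Lambda$ in $\Z^n$. After translating $E$ into $\Lambda$, we let $V_E$ be the span of the monomials $z^x$ with $x\in E$. The choice of translation does not affect the divisors of the elements of $V_E$. A \emph{system} $\cS$ is a finite family of blocks $E$ with positive rational weights $c_E$. Systems may be added and scaled in the obvious way. A \emph{basis divisor} of $\cS$ is a divisor of the form
\[
D_\cS=\sum_E\frac{c_E}{|E|}\sum_{s\in\mathcal B_E}\dv s,
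\]
where each $\mathcal B_E$ is a basis of $V_E$. For a valuation $v$, let $v(\cS)$ be the maximum of $v(D_\cS)$ over all basis divisors. It is attained whenever each $\mathcal B_E$ is adapted to the filtration of $V_E$ by the values of $v$.

We call $\cS$ \emph{feasible} if $v(\cS)\le\ld(v)$ for all $v$ or, equivalently, if all of its basis divisors are log canonical. In this case, $v$ is \emph{tight} if equality holds. Every place of a basis divisor is tight. Conversely, by choosing common adapted bases, we see that any two tight valuations are places of a single basis divisor. Since translation by an element of $T$ preserves each $V_E$, any translate of a tight valuation is tight.

\begin{lem}\label{lem:subtorus}
Let $\cS$ be a feasible system with at least one tight valuation. Then there is a subtorus $T'$ which is the center of a tight valuation and is such that the center of every tight valuation is a union of cosets of $T'$.
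\end{lem}

\begin{proof}
We first show that if the centers $X_0$ and $X_1$ of two tight valuations share a point $z$, then $X_0\cap X_1$ contains the center of a tight valuation. Take a basis divisor $D$ having both valuations as places and a test function $h$ for $X_0\cup X_1$. Apply Lemma~\ref{lem:connected} with $B=\dv h$ on a resolution containing both valuations. It gives places $F_0$ and $F_1$, with centers inside $X_0$ and $X_1$ respectively, which meet over $z$. If $F_0=F_1$, we are done. Otherwise, (F2) gives a place with center inside $X_0\cap X_1$.

Now let $T'$ have minimum dimension among the centers of tight valuations. By translating, we may assume that $1\in T'$. If $X$ is the center of a tight valuation and $z\in X$, then $zT'\cap X$ contains such a center, so minimality implies that $zT'\subseteq X$. Taking $X=T'$ shows that $zT'=T'$ for all $z\in T'$. Thus, $T'$ is an irreducible closed subgroup, that is, a subtorus.
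\end{proof}

We denote this subtorus by $T(\cS)$ and the corresponding primitive sublattice by $\Gamma(\cS)$. If there is no tight valuation, we set $T(\cS)=T$ and $\Gamma(\cS)=\{0\}$. If $\cS+\cR$ is also feasible, then every tight valuation for $\cS$ remains tight, so $\Gamma(\cS)\subseteq\Gamma(\cS+\cR)$.

We say that a system is \emph{$\Gamma$-reduced} if, in each of its blocks, the elements are distinct modulo $\Gamma$. For such a block $E$, no non-zero element of $V_E$ vanishes identically on a coset of the subtorus corresponding to $\Gamma$.

\begin{lem}\label{lem:threshold}
Let $\cS$ be feasible and let $\cR$ be $\Gamma(\cS)$-reduced. Either $\cS+t\cR$ is feasible for all $t\ge0$ or there is a largest $t$ for which it is feasible. In the latter case, this $t$ is rational and $\Gamma(\cS+t\cR)$ strictly contains $\Gamma(\cS)$.
\end{lem}

\begin{proof}
The choices of bases form an algebraic family. By (F1) and (F3), the feasibility of $\cS+t\cR$ is therefore equivalent to finitely many inequalities of the form $v(D_\cS)+tv(D_\cR)\le\ld(v)$. If these bound $t$, then the largest solution is rational and gives equality in an inequality with $v(D_\cR)>0$. This $v$ is tight for $\cS+t\cR$. Since $\cR$ is reduced, the center of $v$ contains no coset of $T(\cS)$. By Lemma~\ref{lem:subtorus}, $T(\cS+t\cR)\ne T(\cS)$.
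\end{proof}

The next lemma says that, once $\cS$ is in place, further blocks only matter modulo $\Gamma(\cS)$.

\begin{lem}\label{lem:representatives}
Let $\cS$ be feasible and let $\cR$ be $\Gamma(\cS)$-reduced. Form $\cR'$ from $\cR$ by replacing each element of each block by a vector congruent to it modulo $\Gamma(\cS)$. If $\cS+\cR$ is feasible, then so is $\cS+\cR'$ and $\Gamma(\cS+\cR')=\Gamma(\cS+\cR)$.
\end{lem}

\begin{proof}
We may assume that $T_0=T(\cS)$ is not $T$, since otherwise $\cR'=\cR$. The main step is the following claim.

\vspace{2mm}
\noindent{\bf Claim.} If $\cS+\cR$ is feasible and $T_1=T(\cS+\cR)$ is not $T_0$, then there is a valuation $v$ with center $T_1$ such that $v(\cS+\cR')\ge\ld(v)$.
\vspace{2mm}

To prove the claim, choose a valuation $v_0$ with center $T_0$ which is tight for $\cS$ and a valuation $v_1$ with center $T_1$ which is tight for $\cS+\cR$. Let $D=D_\cS+D_\cR$ be a basis divisor having both as places. Let $h_0$ and $h_1$ be test functions for $T_0$ and $T_1$ and fix a log resolution of $D+\dv(h_0h_1)$ containing $v_0$ and $v_1$. For $1\ll N_1\ll N_2$, put
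\[
B=\dv h_0-N_1D_\cR+N_2\dv h_1.
\]
The places $F$ on the resolution with $\ord_F(B)>0$ are of two types. Those of the first type have center inside $T_0$ and satisfy $\ord_F(D_\cR)=0$, while those of the second type have center inside $T_1$. A place of the first type is tight for $\cS$, so its center is all of $T_0$ and the two types are disjoint. Both types occur over $1$, as $v_0$ and $v_1$ show. By Lemma~\ref{lem:connected}, some place $F_0$ of the first type meets some place $F_1$ of the second.

Let $v$ be the place given by (F2), with weight $N$ on $F_0$ and weight $1$ on $F_1$. Its center lies in $T_1$, so it equals $T_1$. If $s$ is one of the basis elements appearing in $D_\cR$, then $v(s)=\ord_{F_1}(s)$, which is independent of $N$. Replacing the monomials of $s$ by their counterparts in $\cR'$ gives a polynomial $s'$ such that $s-s'$ vanishes on $T_0$, and hence $v(s-s')\ge N$. For large $N$, it follows that $v(s')=v(s)$ for every $s$. The $s'$ form bases for the blocks of $\cR'$, so $v(\cS+\cR')\ge v(D)=\ld(v)$, proving the claim.

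Suppose now that $\cS+\cR'$ is not feasible. By Lemma~\ref{lem:threshold}, there is $t<1$ such that $\cS+t\cR'$ is feasible and its subtorus is smaller than $T_0$. The claim, with the roles of $\cR$ and $\cR'$ reversed, gives a valuation $v$ centered on this subtorus with $v(\cS)+tv(\cR)\ge\ld(v)$. As $v$ cannot be tight for $\cS$, we have $v(\cR)>0$, contradicting the feasibility of $\cS+\cR$. Thus, both systems are feasible. The claim now shows that $T(\cS+\cR')\subseteq T(\cS+\cR)$, an inclusion which is automatic when $T(\cS+\cR)=T_0$. The reverse inclusion follows by symmetry.
\end{proof}

\subsection{Covering and entropy}

In this subsection, we fix a feasible system $\cS$ and write $\Gamma=\Gamma(\cS)$ and $T'=T(\cS)$. A splitting $\Lambda=\Gamma\oplus\Z^m$ gives a decomposition $T=T''\times T'$, where $T''=\Hom(\Gamma,\C^*)$ and $T'=(\C^*)^m$. Let $P(\cS)=\sum_Ec_E\conv(E)$. We first show that this polytope is large in the directions of $\Gamma$.

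\begin{lem}\label{lem:product}
The set $P(\cS)+\Gamma$ contains a translate of the span of $\Gamma$. Moreover, if $\Gamma\ne\{0\}$, then there is a valuation $\ord_F$ over $T''$ with center $\{1\}$ such that $\ord_{F\times T'}$ is tight.
\end{lem}

\begin{proof}
We may assume that $\Gamma\ne\{0\}$. Let $v$ be a tight valuation with center $T'$. Choose a homomorphism $\omega:\Lambda/\Gamma\to\Z$ which is injective on the image of each translated block and let $\gamma:\C^*\to T'$ be the corresponding one-parameter subgroup. For each block $E$, take a basis of $V_E$ adapted both to $v$ and to the filtration by the spaces $\mathrm{span}\{z^x:\omega(x)\ge j\}$. For a basis element $s$, let $j$ be the least value of $\omega$ on its monomials and put $s_t(z)=t^{-j}s(\gamma(t)z)$. This family extends to $t=0$. The limits $s_0$ again form a basis of $V_E$ and each of them is supported on a single coset of $\Gamma$. We obtain a family of basis divisors $D_t$ for $t\in\C$, all of which are log canonical.

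For $t\ne0$, a translate of $v$ with center $T'$ is a place of $D_t$. Hence, if $h\neq0$ vanishes on $T'$ and $\eta>0$ is rational, the log canonical threshold of $D_t+\eta\dv h$ at $1$ is at most $\ld(v)/(\ld(v)+\eta)$. By (F3), the same bound holds at $t=0$. Since $\eta$ is arbitrary, $h$ vanishes on some center of $D_0$. Taking $h$ to be a test function for $T'$, we conclude that $D_0$ has a center inside $T'$, which must be $T'$ itself.

Each $s_0$ is a monomial times a function on $T''$, so $D_0$ is the pullback of a divisor on $T''$. By (F1), this divisor is log canonical and has $\{1\}$ as a center. Any of its places $\ord_F$ with this center has the required property. Finally, the polytope that Lemma~\ref{lem:hormander} associates with this divisor has a translate inside $P(\cS)$.
\end{proof}

In the remaining $m$ directions, the blocks must be small on average.

\begin{lem}\label{lem:entropy}
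Suppose that $m\ge1$. Let $R:\Z^n\to\Gamma$ be any map with $R(x+\gamma)=R(x)+\gamma$ for all $x\in\Z^n$ and $\gamma\in\Gamma$. For each block $E$, let $X_E$ be uniformly distributed on $E$ and put $h_E=\Ent(X_E\mid R(X_E))$. Then
\[
\sum_Ec_E\left(e^{h_E/m-1}-1\right)\le1.
\]
\end{lem}

\begin{proof}
Take $F$ as in Lemma~\ref{lem:product} and let $v_0=\ord_{F\times T'}$. Choose local coordinates $y_1,y_2,\dots$ at a general point of $F$, with $F=\{y_1=0\}$, and use the coordinates $t_j=z_j-1$ on $T'$. Every Laurent polynomial on $T$ then has an expansion in the monomials $y^\alpha t^\beta$. Order these monomials first by $\alpha_1$, then by $|\beta|=\sum_j\beta_j$, then lexicographically by $\beta$ and finally lexicographically by $\alpha$. The \emph{initial monomial} of a non-zero series is the least monomial occurring in it. If $\Gamma=\{0\}$, there are no variables $y$ and the argument below applies with $v_0$ and $\ld(v_0)$ replaced by zero.

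The elements of $V_E$ have exactly $|E|$ different initial monomials. Let $(\alpha,\beta)$ be the exponent of one of these chosen uniformly at random and put $\mu_E=\E|\beta|$. We first show that
\begin{equation}\label{eq:order}
\sum_Ec_E\mu_E\le m.
\end{equation}
Let $v_N$ be the monomial valuation along $F\times\{1\}$ with weight $N$ on $y_1$ and weight $1$ on each $t_j$, so that $\ld(v_N)=N\ld(v_0)+m$. A basis of $V_E$ with distinct initial monomials is adapted to $v_0$. For large $N$, its member with initial monomial $y^\alpha t^\beta$ has value $N\alpha_1+|\beta|$ under $v_N$. Therefore, $v_N(\cS)\ge Nv_0(\cS)+\sum_Ec_E\mu_E$. Since $\cS$ is feasible and $v_0$ is tight, (\ref{eq:order}) follows.

Next, we fix $E$ and show that
\begin{equation}\label{eq:alpha}
\Ent(\alpha)\le\Ent(R(X_E)).
\end{equation}
Write the points of the translated block as $x=(\gamma,u)\in\Gamma\oplus\Z^m$. Then $R$ takes the form $\gamma-\sigma(u)$ for some function $\sigma:\Z^m\to\Gamma$. Any non-zero $s\in V_E$ can be written as $\sum_uf_uz^{\sigma(u)}z^u$, where the $f_u$ are combinations of the monomials $z^{R(x)}$ with $x$ in the support of $s$. Put $s^*=\sum_uf_uz^u$. We have $v_0(s^*)=\min_u\ord_F(f_u)$, while each $z^{\sigma(u)}-1$ vanishes on $F$. Hence, $v_0(s-s^*)>v_0(s^*)$, so $s$ and $s^*$ have the same initial monomial $y^\alpha t^\beta$. By considering the coefficient of $t^\beta$ in $s^*$, we see that $y^\alpha$ is the initial monomial of a linear combination of the $f_u$.

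List the values of $R(X_E)$ as $R_1,R_2,\dots$, with probabilities $p_1\ge p_2\ge\cdots$. Define $\alpha^{(1)},\alpha^{(2)},\dots$ so that the first $i$ of them are the initial exponents of the span of $z^{R_1},\dots,z^{R_i}$. The monomials $z^x$ with $R(x)\in\{R_1,\dots,R_i\}$ span a subspace of $V_E$ of dimension $(p_1+\dots+p_i)|E|$. By the previous paragraph, all initial monomials of this subspace have $\alpha\in\{\alpha^{(1)},\dots,\alpha^{(i)}\}$. Thus, writing $\alpha=\alpha^{(J)}$, we have $\mathbb P(J\le i)\ge p_1+\dots+p_i$ for every $i$. As $\log(1/p_i)$ is non-decreasing in $i$, Gibbs' inequality gives
\[
\Ent(\alpha)\le\E\log(1/p_J)\le\sum_ip_i\log(1/p_i),
\]
which is (\ref{eq:alpha}).

It follows that $\Ent(\beta)\ge\log|E|-\Ent(R(X_E))=h_E$. On the other hand, a non-negative integer random variable with mean $\mu$ has entropy at most $1+\log(1+\mu)$, so $\Ent(\beta)\le m+m\log(1+\mu_E/m)$. Hence, $\mu_E\ge m(e^{h_E/m-1}-1)$ and the lemma follows from (\ref{eq:order}).
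\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

Let $q$ be a large integer and let $X$ be a random point of $\Z^n$ with $\mathbb P(X=x)$ proportional to $\lfloor q^2f(x/q)\rfloor$. Then $X\in qK$, $\E X=0$ and, for each fixed $y\in\Z^n$, as $q\to\infty$,
\begin{equation}\label{eq:tv}
\dtv(X,X+y)=(\|y\|_f+o(1))/q.
\end{equation}

For each primitive sublattice $\Gamma$ of $\Lambda$, we define a $\Gamma$-reduced system $\cR_\Gamma$ from the level sets of $X$ modulo $\Gamma$. Let $p$ be the law of $X+\Gamma$ on $\Z^n/\Gamma$. Given $X$, choose $U$ uniformly from $(0,p(X+\Gamma)]$ and let
\[
\cE_\Gamma=\{x\in(X+\Lambda)/\Gamma:p(x)\ge U\}.
\]
Conditional on $\cE_\Gamma$, the point $X+\Gamma$ is uniformly distributed on $\cE_\Gamma$. The pair $(X+\Gamma,U)$ is uniform on the region under the graph of $p$ and $\cE_\Gamma$ depends only on $U$ and $X+\Lambda$. Therefore, for $y\in\Lambda$,
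\begin{equation}\label{eq:tv2}
\dtv\big((X+\Gamma,\cE_\Gamma),(X+y+\Gamma,\cE_\Gamma)\big)\le\dtv(X+\Gamma,X+y+\Gamma)\le\dtv(X,X+y).
\end{equation}
The system $\cR_\Gamma$ has one block for each of the finitely many values $\cE$ of $\cE_\Gamma$. It consists of a representative in $qK$ for each element of $\cE$ and has weight $\mathbb P(\cE_\Gamma=\cE)/q$.

We now build a feasible system in stages, starting with the empty system $\cS_0$. Given $\cS_\nu$, let $\Gamma_\nu=\Gamma(\cS_\nu)$ and put $\cS_{\nu+1}=\cS_\nu+t_\nu\cR_{\Gamma_\nu}$, where $t_\nu$ is as large as possible subject to feasibility and to $t_0+\dots+t_\nu\le1$. By Lemma~\ref{lem:threshold}, the rank of $\Gamma_\nu$ increases at each stage until the sum of the $t_\nu$ reaches $1$. We therefore arrive at a feasible system
\[
\cS=\sum_\nu t_\nu\cR_{\Gamma_\nu},\qquad\sum_\nu t_\nu=1,
\]
where $\Gamma=\Gamma(\cS)$ contains every $\Gamma_\nu$. We have $P(\cS)\subseteq K$ by convexity and $P(\cS)\subseteq W$ because $\E X=0$. If $\Gamma=\Lambda$, then Lemma~\ref{lem:product} gives $W\subseteq K+\Lambda$, as required.

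Suppose then that $\Gamma\ne\Lambda$ for all large $q$. By Lemma~\ref{lem:product}, $\Gamma$ is generated by vectors in $\Lambda\cap2K$, so we may let $q\to\infty$ along a sequence for which $\Gamma$ is fixed. Let $m$ be its corank and take $w_1,\dots,w_m$ as in the statement. After enlarging and perturbing them slightly, we may assume that there are a positive integer $L$ and a number $\epsilon>0$ with
\[
Lw_j\in\Lambda\qquad\text{and}\qquad\|w_j\|_f<\frac1{e(1+\epsilon)}\qquad\text{for all }j.
\]
The lattice generated by $\Gamma$ and the $Lw_j$ has finite index $\iota\ge L^m$ in $\Lambda$. Fix representatives $y_1,\dots,y_\iota$ for its cosets in $\Lambda$ and also a set of representatives for $\Z^n/\Lambda$. Each $x\in\Z^n$ can then be written uniquely as
\[
x=x_0+y_J+\sum_{j=1}^mN_jLw_j+R,
\]
where $x_0$ is the representative of $x+\Lambda$, $J\in[\iota]$, $N=(N_j)\in\Z^m$ and $R=R(x)\in\Gamma$.

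For each $\nu$, choose a splitting $\Gamma=\Gamma_\nu\oplus\Gamma_\nu'$. Replace each element in each block of $\cR_{\Gamma_\nu}$ by the unique vector $x$ congruent to it modulo $\Gamma_\nu$ with $R(x)\in\Gamma_\nu'$. We make these changes from the last value of $\nu$ to the first, applying Lemma~\ref{lem:representatives} each time with $\cS_\nu$ as the first system and the sum of the remaining terms as the second. The resulting system is feasible and its lattice is still $\Gamma$.

For the new blocks from stage $\nu$, knowing $R$ is the same as knowing $R+\Gamma_\nu$. The weighted average of $h_E$ over these blocks is therefore $\Ent(J,N\mid\Omega)$, where $J$, $N$ and $R$ are now the coordinates of $X$ and $\Omega=(R+\Gamma_\nu,\cE_{\Gamma_\nu})$. Adding $y_{i'}-y_i$ to a vector with $J=i$ changes $J$ to $i'$ and leaves its other coordinates unchanged. By (\ref{eq:tv}) and (\ref{eq:tv2}), the conditional law of $J$ given $(N,\Omega)$ is thus within $o(1)$ of uniform on average, so
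\[
\Ent(J\mid N,\Omega)=\log\iota-o(1).
\]
Similarly, adding $Lw_j$ increases $N_j$ by one and changes nothing else. The largest atom of an integer random variable is at most its total variation distance from its translate by one. Conditioning on $\Omega$ and on the other coordinates of $N$ and using Jensen's inequality, we obtain
\[
\Ent(N\mid\Omega)\ge\sum_{j=1}^m\Ent\big(N_j\mid(N_i)_{i\ne j},\Omega\big)\ge\sum_{j=1}^m\log\frac q{L\|w_j\|_f+o(1)}.
\]
These estimates are uniform in $\nu$. Since $\iota\ge L^m$, they give $\Ent(J,N\mid\Omega)\ge m\log(e(1+\epsilon)q)$ for large $q$. Lemma~\ref{lem:entropy} and another application of Jensen's inequality now yield
\[
1\ge\sum_\nu\frac{t_\nu}q\big((1+\epsilon)q-1\big)=1+\epsilon-\frac1q,
\]
which is false for large $q$. \qed

\section{The structure of subset sums}\label{sec:structure}

\subsection{Finding a lattice of relations}

The lattice of all relations need not satisfy the hypothesis of Theorem~\ref{thm:cover}. We show that a sublattice minimizing a suitable potential does satisfy it.

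\begin{lem}\label{lem:sublattice}
There is a constant $C$ such that the following holds for all $M\ge C$. If $\Lambda$ has index $e^k$ in $\Z^n$, then there are a set $I\subseteq[n]$ with $n-|I|\le CMk$ and a sublattice $\Lambda_0\subseteq\Lambda\cap\Z^I$, with span $W$, such that
\begin{enumerate}
\item $W$ has codimension at most $8k/\log M$ in $\R^I$,
\item for each $i\in I$, the unit vector $e_i$ is at Euclidean distance at most $M^{-1/2}$ from $W$ and
\item every point of $W$ is at $\ell_\infty$-distance at most $1.39$ from $\Lambda_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $2.78\cdot0.36>1$, there is an even probability density $g$ supported in $[-1.39,1.39]$ which is the square of a smooth function, is non-increasing on $[0,\infty)$ and has $g(0)\le0.36$. Let $f(x)=\prod_ig(x_i)$. Then $\|e_i\|_f=g(0)$ and, by the Cauchy--Schwarz inequality, $\|w\|_f\le\frac12(\int g'^2/g)^{1/2}|w|$. We may therefore fix an absolute constant $0<\kappa<1/3$ with
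\begin{equation}\label{eq:norm}
\|e_i\|_f\le0.36\qquad\text{and}\qquad\|w\|_f\le0.36|w|/\kappa\quad\text{for all }w.
\end{equation}
Put $\theta=1/(400\log(1/\kappa))$, $\beta=\theta/(2M)$ and $\tau=1/(\kappa\sqrt M)$. We assume that $M\ge\kappa^{-4}$ and $\tau\le1/400$.

For a subspace $U$ of $\R^n$, with orthogonal projection $P_U$, define
\[
\mu(U)=\max_{J\subseteq[n]}\kappa^{\dim U-|J|}\vol(P_Ue_j:j\in J),
\]
noting that $\mu(U)\ge\kappa^{\dim U}$. For a sublattice $\Gamma\subseteq\Lambda$ of corank $c$, let
\[
\Delta(\Gamma)=\mu(\Gamma^\perp)\det\Gamma\qquad\text{and}\qquad\Phi(\Gamma)=\log\Delta(\Gamma)+\theta\log\det\Gamma+\beta c.
\]
For $B\subseteq[n]$ of size $c$, let $\omega_B(\Gamma)=\vol(\Gamma,(e_j)_{j\in B})$, a non-negative integer. By the Cauchy--Binet formula,
\begin{equation}\label{eq:plucker}
\Delta(\Gamma)=\max_J\kappa^{c-|J|}\Big(\sum_{B\supseteq J}\omega_B(\Gamma)^2\Big)^{1/2}.
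\end{equation}
In particular, $\Delta(\Gamma)\ge1$, so all three terms of $\Phi$ are non-negative. There are only finitely many sublattices with bounded determinant, so we may choose $\Lambda_0$ to minimize $\Phi$. Then $\Phi(\Lambda_0)\le\Phi(\Lambda)\le2k$.

Let $I$ be the set of coordinates that do not vanish identically on $\Lambda_0$. Then $n-|I|$ is at most the corank of $\Lambda_0$, which is at most $2k/\beta=O(Mk)$. Let $U_0$ be the orthogonal complement of $W$ in $\R^I$ and let $d=\dim U_0$. Observe that $\mu(\R^{[n]\setminus I}\oplus V)=\mu(V)$ for every subspace $V$ of $\R^I$.

To prove (ii), fix $i\in I$ and let $\Gamma=\{x\in\Lambda_0:x_i=0\}$. If the $i^{\textrm{th}}$ coordinate maps $\Lambda_0$ onto $s\Z$ with $s\ge1$, then $\det\Gamma=|P_We_i|\det\Lambda_0/s$. Moreover, $\omega_B(\Gamma)$ vanishes unless $i\in B$, in which case it equals $\omega_{B\setminus\{i\}}(\Lambda_0)/s$. Hence, (\ref{eq:plucker}) gives $\Delta(\Gamma)\le\Delta(\Lambda_0)$. By minimality,
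\[
0\le\theta\log|P_We_i|+\beta\le-\frac\theta2|P_{U_0}e_i|^2+\beta,
\]
which is (ii).

For (i), choose $B$ with $\omega_B(\Lambda_0)\ge1$. By Hadamard's inequality and (ii), we have $\omega_B(\Lambda_0)\le M^{-d/2}\det\Lambda_0$. Therefore,
\[
e^{2k}\ge\Delta(\Lambda_0)\ge\kappa^d\det\Lambda_0\ge(\kappa\sqrt M)^d\ge M^{d/4}.
\]

For (iii), we check the hypothesis of Theorem~\ref{thm:cover}. Let $\Gamma$ have corank $m\ge1$ in $\Lambda_0$ and let $U$ be its orthogonal complement in $W$. For $J\subseteq I$, expand the exterior product of the vectors $P_Ue_j+P_{U_0}e_j$ with $j\in J$. Using (ii), we find that
\[
\kappa^{d+m-|J|}\vol(P_{U\oplus U_0}e_j:j\in J)\le\kappa^d\mu(U)\sum_{s\le m}\binom{|J|}s\tau^{|J|-s}\le\kappa^d\mu(U)(1-\tau)^{-m},
\]
where the last step follows from $\sum_s\binom{|J|}s(1-\tau)^s\tau^{|J|-s}=1$. Thus,
\[
\mu(\Gamma^\perp)\le(1-\tau)^{-m}\mu(U)\mu(\Lambda_0^\perp).
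\]
Write $x=\log(\det\Gamma/\det\Lambda_0)$ and $y=\log\mu(U)\ge m\log\kappa$. The inequality $\Phi(\Gamma)\ge\Phi(\Lambda_0)$ now gives $(1+\theta)x+y\ge-m(\beta-\log(1-\tau))$, so
\[
(1+\theta)(x+y)\ge-m\big(\theta\log(1/\kappa)+\beta-\log(1-\tau)\big)\ge-m/100.
\]
In particular, $\mu(U)\det\Gamma\ge e^{-m/100}\det\Lambda_0$.

Let $J\subseteq I$ attain the maximum in the definition of $\mu(U)$. Take the vectors $P_We_j$ with $j\in J$, together with $m-|J|$ vectors of length $\kappa$ in $U$ which are orthogonal to these and to each other. The projections of these $m$ vectors to $U$ span a parallelepiped of volume $\mu(U)$. By (\ref{eq:norm}) and (ii), each vector has $\|\cdot\|_f$-norm at most $0.36(1+\tau)$. Multiplying them by $e^{1/100}$ gives $w_1,\dots,w_m\in W$ with
\[
\|w_j\|_f<0.365<1/e\qquad\text{and}\qquad\vol(\Gamma,w_1,\dots,w_m)\ge\det\Lambda_0.
\]
Theorem~\ref{thm:cover} with $K=[-1.39,1.39]^n$ now gives (iii).
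\end{proof}

To use this lemma in a torsion-free group, we pass to a small finite quotient without creating any new short relations.

\begin{lem}\label{lem:model}
Let $A=(a_1,\dots,a_n)$ be a non-empty sequence of non-zero elements in a torsion-free abelian group. Then there is a lattice $\Lambda\subseteq\Z^n$ of index at most $|\Sigma(A)|^{O(1)}$ such that $\sum_ix_ia_i=0$ for all $x\in\Lambda\cap[-2,2]^n$.
\end{lem}

\begin{proof}
Let $S$ be the set of non-zero values of $\sum_ix_ia_i$ with $x\in\Z^n\cap[-2,2]^n$ and choose one such vector $x^s$ for each $s\in S$. Note that $|S|\le|\Sigma(A)|^4$ and $n<|\Sigma(A)|$. Let $\mathcal B$ be a maximal linearly independent set of relations between the $a_i$ with coefficients in $[-4,4]$ and let $\Gamma$ be the set of integer points in its span. All elements of $\Gamma$ are relations, so each $x^s$ is non-zero in the free abelian group $\Z^n/\Gamma$. Moreover, every integer vector in $[-2,2]^n$ which is not a relation is congruent modulo $\Gamma$ to some $x^s$.

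If a prime divides $x^s$ in $\Z^n/\Gamma$, then it divides every maximal minor of the matrix with rows $\mathcal B\cup\{x^s\}$. One of these minors is non-zero and at most $(4n)^n$ in absolute value. Hence, at most $|S|n\log_2(4n)$ primes divide some $x^s$ and there is a prime $p$ with $|S|<p\le|\Sigma(A)|^{O(1)}$ which divides none of them. A uniformly random homomorphism $\Z^n/\Gamma\to\Z_p$ vanishes at each $x^s$ with probability $1/p$, so some homomorphism vanishes at none. We take $\Lambda$ to be its kernel in $\Z^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We may assume that the terms $a_1,\dots,a_n$ of $A$ are non-zero, since zero terms can be lifted to zero. Let $\Lambda_A=\{x\in\Z^n:\sum_ix_ia_i=0\}$. If $G$ is finite, we apply Lemma~\ref{lem:sublattice} to $\Lambda_A$, which has index at most $|G|$. If $G$ is torsion-free, we apply it to the lattice from Lemma~\ref{lem:model}. In this case, part (iii) of Lemma~\ref{lem:sublattice} implies that $\Lambda_0$ is generated by integer vectors in $[-2.78,2.78]^n$, so again $\Lambda_0\subseteq\Lambda_A$. For $C$ sufficiently large, we obtain a set $I$ omitting at most $CMk$ indices and a subspace $W$ of codimension at most $d_0$ in $\R^I$. We replace $\Lambda_0$ by $\Lambda_A\cap W$, which preserves the conclusions of the lemma.

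If some vector in $(\Lambda_A\cap\Z^I)\setminus W$ is at $\ell_\infty$-distance at most $1/(100d_0)$ from $W$, we enlarge $W$ to include it and again put $\Lambda_0=\Lambda_A\cap W$. This increases the $\ell_\infty$-covering radius of $\Lambda_0$ in $W$ by at most $1/(200d_0)$ and can happen at most $d_0$ times. When no such vector remains, the covering radius is at most $1.395$ and each $e_i$ with $i\in I$ is still within distance $M^{-1/2}$ of $W$.

Let $H=\Z^I/\Lambda_0$, let $b_i$ be the class of $e_i$ and let $\phi$ be the homomorphism with $\phi(b_i)=a_i$. We identify $\R^I/W$ with $\R^d$ so that the image of $\Z^I$ is $\Z^d$. The torsion subgroup $F=(\Z^I\cap W)/\Lambda_0$ embeds in $G$, so it is trivial if $G$ is torsion-free. Part (iv) is the condition under which we stopped enlarging $W$.

For (i), let $y\in\Z^I$ represent $h$. The assumption on $\bar h$ says that $y-x\in W$ for some $x\in[2/5,3/5]^I$. Choose $\lambda\in\Lambda_0$ with $\|y-x-\lambda\|_\infty\le1.395$. Then $y-\lambda$ is an integer vector in $(-1,2)^I$, so it expresses $h$ as a subset sum.

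Let $P$ be the orthogonal projection of $\R^I$ onto the orthogonal complement of $W$. Its entries satisfy $|P_{ij}|\le|Pe_i||Pe_j|\le1/M$. Since $Pe_i\equiv e_i$ modulo $W$, we have $\bar b_i=\sum_jP_{ij}\bar b_j\in Z/M$, which is (iii).

The second inclusion in (ii) is clear. For the first, it suffices by (i) to find a point of $\Z^d$ in $\frac12\sum_i\bar b_i+Z/(2M)$, as $1/11+1/(2M)\le1/10$. We may assume that $d\ge1$. By the Cauchy--Binet formula, $(P_{ii})_{i\in I}$ is a convex combination, with rational coefficients, of the indicator vectors of those sets $B$ for which $(\bar b_i)_{i\in B}$ is a basis of $\R^d$. For each such $B$, the divisor $\sum_{i\in B}\dv(z^{\bar b_i}-1)$ on $(\C^*)^d$ is reduced, with normal crossings and with multiplicity $d$ at $1$. It is therefore log canonical and the order of vanishing at $1$ is one of its places. Both properties pass to convex combinations. By Lemma~\ref{lem:hormander}, every translate of $\sum_i[0,P_{ii}]\bar b_i$ meets $\Z^d$. Since $P_{ii}\le1/M$, so does every translate of $Z/(2M)$. \qed

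\section{Criteria for completeness}\label{sec:dual}

\subsection{Proof of Theorem~\ref{thm:dual}}

We pass from the progression $Q_{1/11}$ to the set $B_\epsilon(A')$ by an eigenvalue argument of the kind used for codes by Navon and Samorodnitsky~\cite{NS}. For a convex body $K$ in a Euclidean space, let $\lambda(K)$ be its first Dirichlet eigenvalue, the infimum of $\int|\nabla\psi|^2$ over smooth $\psi$ supported in $K$ with $\int\psi^2=1$. A theorem of Brascamp and Lieb~\cite{BL} says that $\lambda$ is convex with respect to Minkowski combinations. The proof of the following lemma combines this with a form of volume sampling (see, for example,~\cite{DW}).

\begin{lem}\label{lem:eigen}
Let $b_1,\dots,b_n$ span $\R^d$ and let $Z=\sum_i[-1,1]b_i$. Then there is an inner product on $\R^d$ for which $\lambda(Z)\le\pi^2d$ and $\sum_i|\langle\xi,b_i\rangle|\le\sqrt d\,|\xi|$ for all $\xi$.
\end{lem}

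\begin{proof}
We may assume that the $b_i$ are non-zero. By a theorem of Lewis~\cite{Lew}, there is an inner product for which $b_i=c_iu_i$, where the $u_i$ are unit vectors, $c_i>0$ and $\sum_ic_iu_iu_i^{T}$ is the identity. In particular, $c_i\le1$ and $\sum_ic_i=d$, so the second inequality follows from the Cauchy--Schwarz inequality.

For $S\subseteq[n]$, let $Z_S=\sum_{i\in S}[-1,1]u_i$ and $M_S=\sum_{i\in S}u_iu_i^T$. If $M_S$ is invertible, we claim that
\begin{equation}\label{eq:eigen}
\lambda(Z_S)\le\frac{\pi^2}4\operatorname{tr}M_S^{-1}.
\end{equation}
Indeed, let $\varphi(x)=\prod_{i\in S}\cos(\pi x_i/2)$ on $[-1,1]^S$ and let $\psi^2$ be the density of $\sum_ix_iu_i$ when $x$ has density $\varphi^2$. Any $v\in\R^d$ equals $\sum_iw_iu_i$ for some $w$ with $|w|^2=v^TM_S^{-1}v$. The Cauchy--Schwarz inequality along the fibers gives $\int|\partial_v\psi|^2\le\int|\partial_w\varphi|^2=\pi^2|w|^2/4$. Summing over an orthonormal basis proves (\ref{eq:eigen}).

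Now include each $i$ in $S$ independently with probability $c_i$. The determinant and the adjugate of $M_S$ are affine in each of the indicator variables, so
\[
\E\det M_S=1,\qquad\E\operatorname{tr}\operatorname{adj}M_S=d,\qquad\E[1_{i\in S}\det M_S]=c_i(2-c_i).
\]
Reweight the law of $S$ by $\det M_S$. Under the new law, $M_S$ is invertible, the mean of $\operatorname{tr}M_S^{-1}$ is at most $d$ and each $i$ belongs to $S$ with probability at most $2c_i$. The Minkowski average of the $Z_S$ is therefore contained in $2Z$. By (\ref{eq:eigen}) and the convexity of $\lambda$, we obtain $\lambda(Z)/4=\lambda(2Z)\le\pi^2d/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Apply Theorem~\ref{thm:general} with $M$ a constant large enough that $d\le k$. It suffices to show that every $g\in B_\epsilon(A')$, where $\epsilon=1/(55k)$, lies in $Q_{1/11}$. Since $Q_{1/11}$ is a union of cosets of $\phi(F)$, we may pass to $G/\phi(F)$ and assume that $H=\Z^d$. Every character which vanishes on $A'$ also vanishes at $g$, so $g=\phi(h)$ for some $h\in\Z^d$. In particular, we may assume that $d\ge1$.

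Give $\R^d$ the inner product from Lemma~\ref{lem:eigen}. As $22^2\pi^2<4800$, there is a smooth function $\psi$ supported in $Z/22$ with $\int\psi^2=1$ and $\int|\nabla\psi|^2\le4800d$. Let $L=\ker\phi$ and define a function on $\R^d/L$ by
\[
\Psi(x)=\Big(\sum_{\ell\in L}\psi(x+\ell)^2\Big)^{1/2}.
\]
Then $\int\Psi^2=1$ and, by the Cauchy--Schwarz inequality, $\int|\nabla\Psi|^2\le4800d$.

The frequencies of $\R^d/L$ are the vectors $\xi$ with $\langle\xi,L\rangle\subseteq\Z$. Each of them defines a character of $\phi(\Z^d)$, which extends to a character $\chi$ of $G$. Hence,
\[
\|\langle\xi,h\rangle\|=\|\chi(g)\|\le\epsilon\sum_{i\in I}|\langle\xi,b_i\rangle|\le\epsilon\sqrt d\,|\xi|.
\]
By Plancherel's theorem,
\[
\int|\Psi(x+h)-\Psi(x)|^2\,dx\le\epsilon^2d\int|\nabla\Psi|^2\le\frac{4800}{55^2}<2.
\]
The support of $\Psi$ must therefore meet its translate by $h$. That is, $h+L$ meets $Z/11$, so $g\in Q_{1/11}$.
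\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:criterion} and~\ref{cor:ramsey}}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
Take $A'$ and $k$ as in Theorem~\ref{thm:dual}, assuming in (i) that $G$ is non-trivial and noting in (ii) that $k\le2\log N$. Each omitted term contributes at most $1/2$ to the sum in the hypothesis. Hence, for $C$ sufficiently large,
\begin{equation}\label{eq:half}
\frac1{55k}\sum_{a\in A'}\|\chi(a)\|\ge\frac12
\end{equation}
for every character $\chi$ to which the hypothesis applies. In (i), this shows that $B_{1/(55k)}(A')=G$. In (ii), (\ref{eq:half}) holds for $\chi(x)=\theta x$ whenever $\|\theta\|\ge1/(2N)$. For $|\theta|\le1/(2N)$, its left-hand side is proportional to $|\theta|$, so it is at least $N|\theta|$. Therefore, $B_{1/(55k)}(A')$ contains every integer in $[-N,N]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ramsey}]
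Let $m_x=|A_x|/r$, which tends to infinity by the hypothesis. In any $r$-coloring, some color class contains at least $m_x$ elements of $A_x$. By Corollary~\ref{cor:criterion}(ii), the subset sums of any $\lceil m_x/10\rceil$ of these elements contain $4x$ consecutive integers, all at most $2x\lceil m_x/10\rceil$. Each remaining element lies in $(x,2x]$, so adding these elements one at a time extends the interval without creating a gap. For large $x$, every integer in $[xm_x/4,3xm_x/4]$ is therefore a monochromatic subset sum. Since $xm_x$ tends to infinity and the ratio of its consecutive values tends to $1$, these intervals cover all large integers.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} H.~Abban and Z.~Zhuang, K-stability of Fano varieties via admissible flags, \textit{Forum Math. Pi} \textbf{10} (2022), e15.

\bibitem{AS} U.~Angehrn and Y.-T.~Siu, Effective freeness and point separation for adjoint bundles, \textit{Invent. Math.} \textbf{122} (1995), 291--308.

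\bibitem{BB} R.~J.~Berman and B.~Berndtsson, The volume of K\"ahler--Einstein Fano varieties and convex bodies, \textit{J. Reine Angew. Math.} \textbf{723} (2017), 127--152.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \textit{J. Funct. Anal.} \textbf{22} (1976), 366--389.

\bibitem{CDK} R.~Carpenter, C.~Defant and N.~Kravitz, Sets with few subset sums, arXiv:2605.05498.

\bibitem{Cas} J.~W.~S.~Cassels, On the representation of integers as the sums of distinct summands taken from a fixed set, \textit{Acta Sci. Math. (Szeged)} \textbf{21} (1960), 111--124.

\bibitem{CHMZ} L.~Chen, T.~Hu, Y.~Mao and G.~Zhang, Dense subset sum in multi-dimension, arXiv:2607.10343.

\bibitem{CFP} D.~Conlon, J.~Fox and H.~T.~Pham, Subset sums, completeness and colorings, arXiv:2104.14766.

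\bibitem{CFP2} D.~Conlon, J.~Fox and H.~T.~Pham, Homogeneous structures in subset sums and non-averaging sets, arXiv:2311.01416.

\bibitem{Dem} J.-P.~Demailly, \textbf{Complex analytic and differential geometry}, online book, 2012.

\bibitem{DK} J.-P.~Demailly and J.~Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds, \textit{Ann. Sci. \'Ecole Norm. Sup.} \textbf{34} (2001), 525--556.

\bibitem{DW} M.~Derezi\'nski and M.~K.~Warmuth, Reverse iterative volume sampling for linear regression, \textit{J. Mach. Learn. Res.} \textbf{19} (2018), Paper No. 23.

\bibitem{Er} P.~Erd\H{o}s, On the representation of large integers as sums of distinct summands taken from a fixed set, \textit{Acta Arith.} \textbf{7} (1962), 345--354.

\bibitem{Fan} S.~Fan, Strongly complete sets and a conjecture of Erd\H{o}s, preprint, 2026.

\bibitem{Fr} G.~A.~Freiman, New analytical results in subset-sum problem, \textit{Discrete Math.} \textbf{114} (1993), 205--218.

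\bibitem{FO} K.~Fujita and Y.~Odaka, On the K-stability of Fano varieties and anticanonical divisors, \textit{Tohoku Math. J.} \textbf{70} (2018), 511--521.

\bibitem{GFL} S.~Guo, E.~X.~Fang and J.~Lu, Vector balancing via directional total variation, preprint, 2026.

\bibitem{Kaw} Y.~Kawamata, On Fujita's freeness conjecture for 3-folds and 4-folds, \textit{Math. Ann.} \textbf{308} (1997), 491--505.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \textbf{Birational geometry of algebraic varieties}, Cambridge University Press, Cambridge, 1998.

\bibitem{Laz} R.~Lazarsfeld, \textbf{Positivity in algebraic geometry II}, Springer, Berlin, 2004.

\bibitem{Lew} D.~R.~Lewis, Finite dimensional subspaces of $L_p$, \textit{Studia Math.} \textbf{63} (1978), 207--212.

\bibitem{NS} M.~Navon and A.~Samorodnitsky, Linear programming bounds for codes via a covering argument, \textit{Discrete Comput. Geom.} \textbf{41} (2009), 199--207.

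\bibitem{NV} H.~Nguyen and V.~H.~Vu, Optimal inverse Littlewood--Offord theorems, \textit{Adv. Math.} \textbf{226} (2011), 5298--5319.

\bibitem{OAI} OpenAI, Ten advances in mathematics and theoretical computer science, preprint, 2026.

\bibitem{PZ} H.~T.~Pham and D.~Zakharov, Sharp bound for the Erd\H{o}s--Straus non-averaging set problem, arXiv:2410.14624.

\bibitem{Sar} A.~S\'ark\"ozy, Finite addition theorems II, \textit{J. Number Theory} \textbf{48} (1994), 197--218.

\bibitem{SV} E.~Szemer\'edi and V.~H.~Vu, Finite and infinite arithmetic progressions in sumsets, \textit{Ann. of Math.} \textbf{163} (2006), 1--35.

\bibitem{SV2} E.~Szemer\'edi and V.~H.~Vu, Long arithmetic progressions in sumsets: Thresholds and bounds, \textit{J. Amer. Math. Soc.} \textbf{19} (2006), 119--169.

\bibitem{Zh} Z.~Zhuang, Equivariant K-stability and optimal destabilization, \textit{Invent. Math.} \textbf{226} (2021), 195--223.

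\end{thebibliography}
\end{document}
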